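# Strictly Δ-modular integer programs: feasibility for every Δ, and optimization for prime powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that feasibility of strictly Δ-modular integer programs can be decided in randomized polynomial time for every fixed Δ. This was known only for Δ ≤ 4. The result extends to all Δ-modular matrices whose matroid is regular. When Δ is a prime power, we also optimize over strictly Δ-modular programs, in time polynomial in the input size and the additive integrality gap.

## 1. Introduction

An integer $m\times n$ matrix $A$ of rank $n$ is *Δ-modular* if its $n\times n$ minors lie in $[-\Delta,\Delta]$. It is *strictly Δ-modular* if they lie in $\{0,\pm\Delta\}$. It is conjectured that

$$\min\{c^\top x: Ax\le b,\ x\in\mathbb Z^n\}\tag{IP}$$

can be solved in polynomial time for Δ-modular $A$ and fixed Δ. This is open for every $\Delta\ge3$; see [F+] for a recent account.

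The strictly Δ-modular case is Conjecture 2 of Nägele, Nöbel, Santiago and Zenklusen [NNSZ]. They show that it is equivalent to

$$\min\{c^\top x: Tx\le b,\ \gamma(x)=r,\ x\in\mathbb Z^n\},\tag{GTU}$$

where $T$ is totally unimodular (TU), $G$ is an abelian group of order Δ, and $\gamma:\mathbb Z^n\to G$ is a homomorphism. To pass from (IP) to (GTU), take a nonsingular $n\times n$ submatrix $A_B$ and put $T=AA_B^{-1}$ and $G=\mathbb Z^n/A_B\mathbb Z^n$.

**Previous results.**

- Artmann, Weismantel and Zenklusen [AWZ] solved the case $\Delta=2$.
- Nägele, Santiago and Zenklusen [NSaZ] gave a randomized feasibility algorithm for (GTU) with $|G|=3$. It was extended to $|G|\le4$ in [NNSZ].
- For $|G|\ge3$, optimization was known for the base cases of Seymour's decomposition: network matrices (randomized, unary objective) and their transposes (prime-power moduli) [NSuZ, NSaZ].
- Other results for arbitrary Δ restrict the shape of the matrix, for example [FJWY, A+].

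**New results.** All data are integral. Our algorithms never return an infeasible point, and they succeed with probability at least $1/2$.

**Theorem 1.** For every fixed finite abelian group $G$, a randomized polynomial-time algorithm finds a feasible point of (GTU) if one exists. Hence the same holds for strictly Δ-modular (IP), for every fixed Δ.

**Theorem 2.** Let $|G|=\Delta$ be a fixed prime power. Consider (GTU) or strictly Δ-modular (IP), with finite optimum OPT and linear relaxation value LP. In randomized time polynomial in the input size and $1/\varepsilon$, one can find a feasible $x$ with
$$c^\top x-\mathrm{LP}\le(1+\varepsilon)(\mathrm{OPT}-\mathrm{LP}).$$
An exact optimum can be found in randomized time polynomial in the input size and $\mathrm{OPT}-\mathrm{LP}$. In particular, (GTU) with a unary objective is solvable in randomized polynomial time.

**Theorem 3.** For every fixed Δ, feasibility of (IP) can be decided in randomized polynomial time if $A$ is Δ-modular and its row matroid is regular.

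Theorem 1 settles the feasibility version of the conjecture of [NNSZ], with randomization allowed as in the known cases $\Delta=3,4$. Theorem 2 is new already for $\Delta=3$. Theorem 3 covers, for example, all Δ-modular matrices whose nonzero maximal minors are odd, since their matroids are both binary and real-representable.

We do not prove the full conjecture. Derandomization, exact optimization with binary objectives, and optimization when Δ is not a prime power remain open.

**Method.** Shi [Shi] treats integer programs over graphic matroids by a packing-or-covering dichotomy. Either many disjoint circuits obstruct total unimodularity, or a few variables meet all of them, and fixing those variables leaves a flow problem.

Our proof has a similar dichotomy for a different obstruction: summands in Seymour's decomposition that can change their group label without changing their boundary. If there are many, we pass to a quotient of $G$. If there are few, we fix them.

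The remaining flow problem is only a relaxation, and its solutions may create new obstructions. An algebraic filter (Section 4) forces their number to be zero or large. A network construction (Section 5) ensures that all errors can then be repaired. Theorem 3 uses Shi's colouring of coordinates by scaling factors.

Throughout, $K=|G|$, and "constant" means depending only on $K$. To *guess* is to try polynomially many possibilities. We often use that any $K$ elements of $G$ have a nonempty subfamily with sum zero.

## 2. Regular spaces and blocks

Write $d\sqsubseteq v$ if each $d_a$ lies between $0$ and $v_a$. A sum is *conformal* if every term is $\sqsubseteq$ the total. A subspace $L\subseteq\mathbb R^E$ is *regular* if it is the kernel of a TU matrix. We use two classical facts [Sch, Ch. 19].

- A rational subspace is regular if and only if each of its integer vectors is a conformal sum of $\{0,\pm1\}$-vectors of the subspace.
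- If $L$ is regular and $l,u$ are integral, then $P=L\cap[l,u]$ is integral, and every integer point of $NP$ is a sum of $N$ integer points of $P$.

A *block* is a nonempty polytope $P=L\cap[l,u]$ of this kind, with three additional data:

- a homomorphism $\gamma:\mathbb Z^E\to G$, the *label*;
- an integer linear *cost*;
- a *boundary map* $z=(z_1,z_2,z_3)$, where each $z_i$ is zero or $\pm$ a coordinate, and $z_1+z_2+z_3=0$ on $L$.

Put $D=z(P)$. For an integer $z\in D$, let $S(z)$ be the set of labels of the integer points of $P$ with boundary $z$. Let $H(z)$ be the subgroup generated by $S(z)-S(z)$.

The six *roots*, indexed modulo 6, are
$$\alpha_1=(-1,1,0),\quad \alpha_2=(-1,0,1),\quad \alpha_3=(0,-1,1),\quad \alpha_{e+3}=-\alpha_e .$$
They satisfy $\alpha_{e-1}+\alpha_{e+1}=\alpha_e$. At most two roots are $\sqsubseteq$ a given vector, and if there are two they are consecutive. Hence an integer triple with sum zero has a *unique* conformal decomposition into roots.

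**Lemma 4 (exchange).** Let $v\in L$ be integral, and let $w\sqsubseteq z(v)$ be an integer triple with sum zero. Then there is an integral $d\in L$ with $d\sqsubseteq v$ and $z(d)=w$. If $v=x'-x$ with $x,x'\in P$, then $x+d$ and $x'-d$ lie in $P$.

*Proof.* Decompose $v$ conformally into $\{0,\pm1\}$-vectors. The nonzero boundaries of the terms form the root decomposition of $z(v)$. By uniqueness it contains the root decomposition of $w$. Let $d$ be the sum of the corresponding terms. ∎

Edges of $P$ are parallel to support-minimal vectors of $L$. So $D$ is a lattice polygon, possibly degenerate, with edges parallel to roots. Thus $D$ is defined in its plane by bounds on $z_1,z_2,z_3$. The fibres over integer points are integral polytopes, so every $S(z)$ is nonempty.

Call an integer vector $v\in L$ *admissible* if $z(v)\in D$ and $v$ lies in the affine hull of $P\cap z^{-1}(\Phi)$, where $\Phi$ is the smallest face of $D$ containing $z(v)$. It need not lie in $P$.

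**Lemma 5.** If $v$ is admissible and $z=z(v)$, then $\gamma(v)\in S(z)+H(z)$.

*Proof.* The fibre $F$ of $P$ over $z$ meets the relative interior of the preimage of $\Phi$. Hence $v\in\operatorname{aff}F$. Take a rational point $p$ in the relative interior of $F$, and a large $N$ with $Np$ integral. Then $Np+v\in(N+1)F$. So $v$ is a sum of $N+1$ integer points of $F$ minus a sum of $N$ such points. ∎

## 3. Reduction to node problems

An *interface* is the empty set, a single coordinate, or a *triangle*: three coordinates whose only linear relation is $\pm x_a\pm x_b\pm x_c=0$. It defines a boundary map. For a single coordinate we use $(x_a,-x_a,0)$.

**Lemma 6 (gluing).** Suppose the common coordinates of two regular spaces form an interface, with the same relation in both. Then the space of pairs of vectors that agree on the interface is regular.

*Proof.* Decompose both halves of an integer vector conformally. The nonzero boundaries form the same multiset of roots on both sides. Pair these terms, and extend the other terms by zero. ∎

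A *tension* of a digraph is a vector of potential differences along its arcs. Trees like the following appear in [DK, AF].

**Lemma 7.** Let $L\subseteq\mathbb R^E$ be regular, with no coordinate zero or a multiple of another. In polynomial time one can find a tree with bags $E_t$ and regular spaces $L_t\subseteq\mathbb R^{E_t}$ such that:

1. The bags containing any coordinate form a subtree, and adjacent bags meet in an interface.
2. The space $\hat L=\{x: x|_{E_t}\in L_t\text{ for all }t\}$ projects bijectively onto $L$.
3. For each $t$, either $|E_t|\le10$, or $L_t$ is the tension space of a digraph, or $L_t$ is the circulation space of a digraph in which every triangle is the set of arcs at a vertex of degree three.

*Proof.* View coordinates as vectors in the dual space of $L$. Call a set of nonzero, pairwise nonparallel vectors *regular* if, in some basis, they are the columns of a TU matrix.

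We use Seymour's theorem in its algorithmic form [Sey; Sch, Chs. 19–20], read for the columns of $[I\ T]$. A regular set $E$ has at most ten elements, or gives a tension or circulation space, or has a *split*. A split consists of regular sets $E_1,E_2\subseteq\operatorname{span}E$ covering $E$ such that $I=E_1\cap E_2$ is an interface,
$$\operatorname{span}E_1\cap\operatorname{span}E_2=\operatorname{span}I,\qquad \operatorname{rk}E_i>\operatorname{rk}I\quad(i=1,2).$$
The outcome can be found in polynomial time.

In the circulation case, take the digraph connected. It is then 3-edge-connected, and triangles are cuts with three arcs. Suppose neither shore of such a cut is a single vertex. Contracting either shore leaves a graph with at least three vertices and minimum degree at least three, hence with cycle rank at least three. These two graphs form a further split. When no such cut remains, move any loops to new isolated vertices.

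Split bags for as long as possible. An old interface always lies within one of the two new bags. Indeed, two vectors of an old triangle lie in one part, say $E_1$. If the third lies in $E_2$, it lies in $\operatorname{span}I$. It then belongs to $I$, since regular sets of rank $0,1,2$ have at most $0,1,3$ elements. So each old neighbour can be reattached, and properties 1 and 2 are preserved.

Every split satisfies $(\operatorname{rk}E_1)^3+(\operatorname{rk}E_2)^3\le(\operatorname{rk}E)^3$. Hence there are polynomially many bags. ∎

By Lemma 6, $\hat L$ and the space of every subtree are regular. By integrality, the integer points of $\hat L$ and $L$ correspond bijectively.

Write (GTU) as a problem over the regular space $\{(x,Tx)\}$, with bounds on the coordinates. Remove zero coordinates, merge parallel ones, and apply Lemma 7. New coordinates have no bounds, zero label and zero cost. For feasibility take $c=0$.

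Let $x^0$ be an integer optimum without the group constraint. We use the proximity argument of [NSaZ]. If $x^*$ is optimal, decompose $x^*-x^0$ conformally into $\{0,\pm1\}$-vectors. Each term has nonnegative cost. Remove subfamilies with label sum zero until fewer than $K$ terms remain. So we may assume
$$\|x^*-x^0\|_\infty<K.\tag{1}$$
Translate $x^0$ to the origin and restrict all coordinates to $[-K,K]$.

Root the tree, and charge the label and cost of each coordinate to the highest bag containing it. Each subtree is then a block, whose boundary is its interface with its parent. The *table* of a block stores, for each boundary $z$ and each $h\in S(z)$, a cheapest integer point with these values. It has constantly many entries.

We compute the tables from the leaves upwards. At a node $t$, regard each coordinate charged to $t$ as a one-dimensional block. Merge blocks that have the same interface, using Lemma 6 and combining their tables. Guess the label of the block with empty interface, if there is one. Each table entry at $t$ then reduces to the following problem.

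> **Node problem.** We are given $L_t$, bounds within $[-K,K]$, a target $r\in G$, and the tables of blocks $j$ with distinct interfaces in $E_t$. Find an integer $x\in L_t$ within the bounds, and labels $h_j\in S_j(z_j(x))$ with $\sum_jh_j=r$, of minimum total cost.

We tighten the bounds so that they imply $z_j(x)\in D_j$. To *fix* a block is to guess $z_j$ and $h_j$, fix its interface coordinates, subtract $h_j$ from $r$, and delete the block. The zero-sum fact gives:

> **(Z)** Choose default labels $\rho_j(z)\in S_j(z)$. Any solution can be changed, keeping $x$, so that fewer than $K$ blocks have a non-default label. If the defaults are cheapest labels, the cost does not increase.

Bags of size at most ten are handled by enumeration. It remains to treat tension nodes and circulation nodes. There will be polynomially many randomized calls in total. We amplify the success probability of each and verify the final output.

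**Tension nodes.** Fix the potential of one vertex in each component to zero. Encode a potential $\pi$ by the set $\{(v,i):-K|V|\le i\le\pi_v\}$. The feasible potentials form a family $\mathcal R$ that is closed under union and intersection and is given by explicit implications.

An interface involves at most three vertices, and $[\pi_v=i]=[\pi_v\ge i]-[\pi_v\ge i+1]$. Hence $\rho=\sum_j\rho_j(z_j)$ is a $G$-valued polynomial of degree at most three in the incidence vector of the set.

**Circulation nodes.** Subdivide each arc that is an interface. Every block now sits at its own vertex. After possibly negating its boundary map, $z_j$ lists the inflows along the arcs at that vertex.

We will replace these vertices by *networks*. A network is a digraph with integer arc bounds and three terminals, to which the incident arcs are attached. A *flow* $y$ in a network is integral, respects the bounds, and is conserved away from the terminals. Its net outflows at the terminals form the triple $z(y)$.

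## 4. Circulations with a polynomial filter

The next lemma adds a nonlinear condition to the determinant method for exact problems [CGM].

**Lemma 8.** Let $\mathbb F$ be $\mathbb Q$ or a fixed prime field. Suppose we are given

- a digraph with constant-size integer arc bounds;
- constantly many linear equations with unary integer coefficients;
- a polynomial $Q$ over $\mathbb F$ of constant degree in the indicators $[x_a=i]$.

In randomized polynomial time one can find an integer circulation that satisfies the bounds, the equations and $Q\ne0$, if one exists.

*Proof.* Subdivide loops, subtract the lower bounds, and split the arcs into unit arcs. We now seek a 0/1 flow with a prescribed net inflow $\beta_v$ at each vertex $v$.

Form a bipartite graph. On one side are the unit arcs. On the other are $\operatorname{outdeg}(v)+\beta_v$ copies of each vertex $v$; if this number is negative there is no flow. Join each arc to all copies of its two ends, and regard it as used when it is matched to its head. Perfect matchings then give exactly the required flows. The equations stay linear, and $Q$ becomes a multilinear polynomial $\sum_Jq_J\prod_{e\in J}\chi_e$ of constant degree in the incidence vector $\chi$ of the matching.

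Take the symbolic biadjacency determinant, with a variable $Y_e$ for each edge and one extra variable recording the left side of each equation. Extracting the appropriate coefficient gives
$$F(Y)=\sum_M\pm Y^M,$$
summed over the perfect matchings that satisfy the equations. We can evaluate $F$ by interpolation, over an extension field if necessary. By inclusion–exclusion,
$$\sum_M\pm Q(M)\,Y^M=\sum_Jq_J\sum_{J'\subseteq J}(-1)^{|J'|}F\big|_{Y_{J'}=0}.$$
So the left side can also be evaluated in polynomial time. It is nonzero exactly when a required matching exists, and we test this by the Schwartz–Zippel lemma. To find the matching, delete edges for as long as the polynomial stays nonzero. ∎

## 5. A network that simulates the labels of a block

**Proposition 9.** For every block there are a network, affine functions $\lambda$ and $\eta$ of its flows with values in $G$ and $\mathbb Z$, and a subgroup $H\le G$, with the following properties. For every flow $y$ with $z=z(y)\in D$:

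- **(a)** $\lambda(y)\in S(z)+H$.
- **(b)** If $\eta(y)=0$, then $\lambda(y)\in S(z)+H(z)$.
- **(c)** If $\eta(y)<0$, then $H(z)=H$.

Moreover:

- **(d)** Every integer point of $D$ equals $z(y)$ for some flow with $\eta(y)\le0$.

The size of the network, its bounds and the coefficients of $\eta$ are bounded in terms of $D$.

These properties refer only to the sets $S(z)$. So when $D\subseteq[-K,K]^3$, such a network can be found from the table by exhaustive search in constant time. We only need to prove that it exists.

Let $\Lambda$ be the lattice of integer vectors parallel to $\operatorname{aff}P$, and put
$$H=\gamma(\{v\in\Lambda:z(v)=0\}).$$
By Lemma 5, $H(z)=H$ whenever $z$ is in the relative interior of $D$.

Let $\ell_e$ be the signed coordinate that equals $1$ on $\alpha_{e-2}$ and $\alpha_{e-1}$. It is $0$ on $\pm\alpha_e$ and $-1$ on the other two roots. Let $P_e$ be the face of $P$ maximizing $\ell_e\circ z$, and let $\Lambda_e$ be the lattice of integer vectors parallel to it. Choose integer points $x_e\in P_e\cap P_{e+1}$. Then
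$$z(x_e)-z(x_{e-1})=k_e\alpha_e,$$
where $k_1,\dots,k_6\ge0$ are the side lengths of $D$.

We place small networks in parallel on the three terminals. Each one selects vectors of $\Lambda$.

- A *segment* selects one of $0,f$, where $z(f)$ is a root. It is a single unit arc.
- A *fork* selects one of $0,f,g$, where $z(f),z(g)$ are consecutive roots. It consists of two unit paths that share their first or last arc.

Arcs with fixed flow supply an integer offset in $\operatorname{aff}P$. Let $v(y)$ be the offset plus the selected vectors, so that $z(v(y))=z(y)$. Put $\lambda(y)=\gamma(v(y))$. Since $v(y)\in\operatorname{aff}P$, property (a) holds. For (b), it suffices by Lemma 5 to show that $v(y)$ is admissible.

### 5.1 Some side has length zero

In this case there are an integer point $o\in P$ and consecutive roots $\alpha,\beta$ with
$$D=\{z(o)+a\alpha+b\beta:\ 0\le a\le A,\ 0\le b\le B,\ a+b\le C\},$$
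where $\max(A,B)\le C\le A+B$. Put $t=A+B-C$.

For an integer $x\in P$, decompose $x-o$ conformally into $\{0,\pm1\}$-vectors. Dropping the terms with zero boundary keeps $x$ in its fibre. We do this for each point chosen below, and write $x=o+x^\alpha+x^\beta$, grouping the terms by boundary. The vectors $x^\alpha$ and $x^\beta$ are parallel to the faces $b=0$ and $a=0$ of $P$, respectively.

Choose $p$ over $(a,b)=(A,C-A)$ and $q$ over $(C-B,B)$. If $t=0$, use the same point and decomposition for both. Take the offset $o$, a segment for each term of $p^\beta$, and a segment for each term of $q^\alpha$.

If $t\ge1$, also choose $p'$ over $(A-1,C-A+1)$, and add $t$ forks $\{0,f_i,g_i\}$. For $i<t$ put $f_i=p^\alpha-p'^\alpha$ and $g_i=p'^\beta-p^\beta$. Define the last fork by
$$\sum_if_i=p^\alpha-q^\alpha,\qquad \sum_ig_i=q^\beta-p^\beta.$$
Then $z(f_i)=\alpha$ and $z(g_i)=\beta$. The vectors $f_i$, $g_i$ and $f_i-g_i$ are parallel to the faces $b=0$, $a=0$ and $a+b=C$ of $P$, respectively. For the last of these, note that $f_i-g_i=p-p'$ for $i<t$, and that $\sum_i(f_i-g_i)=p-q$.

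We check that every $v(y)$ is admissible.

- If $a=A$, then $v(y)$ is $o+p^\alpha$ plus some terms of $p^\beta$, so it lies in $P$. The case $b=B$ is symmetric. If $a=b=0$, then $v(y)=o$. These cases include all vertices of $D$.
- If $a=0$ or $b=0$, then $v(y)-o$ is parallel to the corresponding face.
- If $a+b=C$, every piece selects a nonzero vector. So $v(y)-p$ is a sum of vectors $g_i-f_i$.
- In the interior of $D$, we only need $v(y)\in\operatorname{aff}P$.

Every integer point of $D$ occurs as a boundary. So we can take $\eta=0$.

### 5.2 All six sides have positive length

Since $\sum_ek_e\alpha_e=0$, we have
$$k_1-k_4=k_3-k_6=k_5-k_2=:t.$$
Shifting the indices by one if necessary, assume $t\ge0$. Put $k=\min(k_2,k_4,k_6)\ge1$. Comparing side lengths shows that $D$ is a translate of the Minkowski sum of

- $k_e-k$ unit segments in direction $\alpha_e$, for each even $e$;
- $t$ copies of $\operatorname{conv}\{0,\alpha_1,\alpha_2\}$;
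- the regular hexagon $\operatorname{conv}\{k\alpha_1,\dots,k\alpha_6\}$.

We first lift the segments and the triangles to $\Lambda$.

**Lemma 10.** If $k_e>\min(k_{e-2},k_{e+2})$, then some $f\in\Lambda_e\cap\Lambda_{e+3}$ has $z(f)=\alpha_e$.

*Proof.* By reflection, assume $k_e>k_{e+2}$. Then
$$z(x_{e+2}-x_{e-1})=(k_e-k_{e+2})\alpha_e+(k_{e+1}+k_{e+2})\alpha_{e+1}.$$
Lemma 4 gives $f$ with $z(f)=\alpha_e$ such that $x_{e-1}+f$ and $x_{e+2}-f$ lie in $P$. Their boundaries place them in $P_e$ and $P_{e+3}$, respectively. ∎

**Lemma 11.** If $t\ge1$, there are $c_e\in\Lambda_e$ for $e=1,3,5$ with $z(c_e)=\alpha_e$ and $c_1+c_3+c_5=0$.

*Proof.* Shrink the integer box $[l,u]$ as far as possible without changing $D$, and choose the $x_e$ again. The lattices $\Lambda_e$ can only shrink, so it suffices to treat this case.

Now, for each coordinate with $l_a<u_a$, each of its two bounds is tight on all of some $P_e$. Otherwise, tightening that bound by one would keep a point of every $P_e$, and so would not change $D$.

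*Step 1: a closed triangle of some size.* For odd $e$, put $p_e=z(x_{e-2})+k_e\alpha_e$. This point lies coordinatewise between $z(x_{e-2})$ and $z(x_e)$, so it is in $D$. Moreover,
$$p_e-p_{e-2}=t\alpha_e,\qquad z(x_e)-p_{e-2}=t\alpha_e+k_{e-1}\alpha_{e-1}.$$
Given an integer $x\in P$ over $p_{e-2}$, Lemma 4 therefore provides a step $d$ such that $x+d\in P$ lies over $p_e$ and $x_e-d\in P_e$.

Take such steps for $e=1,3,5,1,\dots$ until a point repeats. Let $C_e$ be the sum of the steps of index $e$ in one period. Then, for some $N\ge1$,
$$C_e\in\Lambda_e,\qquad z(C_e)=N\alpha_e,\qquad C_1+C_3+C_5=0.$$

*Step 2: signs.* Call $v\in L$ *inward for $e$* if $v_a\ge0$ whenever $l_a$ is tight on all of $P_e$, and $v_a\le0$ whenever $u_a$ is. Vectors of $\Lambda_e$ vanish on these coordinates. Conversely,
$$v\text{ is integral and inward for }e,\quad \ell_e(z(v))=0\quad\Longrightarrow\quad v\in\Lambda_e.\tag{2}$$
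Indeed, a small step along $v$ from a relative interior point of $P_e$ stays in $P_e$.

We claim that $C_{e+2}$ is inward for $e$, for each odd $e$. Suppose that $u_a$ is tight on $P_e$ and that $l_a<u_a$; the other cases are symmetric or trivial. The bound $l_a$ is tight on a face disjoint from $P_e$, hence on $P_{e+2}$, $P_{e+3}$ or $P_{e+4}$.

- If it is tight on $P_{e+2}$, then $(C_{e+2})_a=0$.
- If it is tight on $P_{e+4}$, then $C_e$ and $C_{e+4}$ vanish at $a$, and so does $C_{e+2}$.
- If it is tight on $P_{e+3}$, then $(x_{e+2})_a=l_a$. Each step $d$ of index $e+2$ has $x_{e+2}-d\in P$, so $d_a\le0$.

This proves the claim. It follows that $C_1$ and $C_1+C_3=-C_5$ are both inward for $1$ and for $5$.

*Step 3: reduction to unit size.* By Lemma 4, choose $c_3\sqsubseteq C_3$ with $z(c_3)=\alpha_3$. By (2), $c_3\in\Lambda_3$.

The vector $v=C_1+c_3$ lies coordinatewise between $C_1$ and $C_1+C_3$, so it is inward for $1$ and $5$. Its boundary is $(N-1)\alpha_1+\alpha_2$. Choose $d\sqsubseteq v$ with $z(d)=\alpha_2=-\alpha_5$. Both $d$ and $v-d$ are inward for $1$ and $5$. By (2), $d\in\Lambda_5$ and $v-d\in\Lambda_1$.

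Now put $c_5=-d$ and $c_1=d-c_3=C_1-(v-d)$. ∎

**The network.** For each even $e$, take $k_e-k$ segments given by Lemma 10. Take also $t$ forks $\{0,c_1,-c_5\}$ given by Lemma 11.

From $x_e-x_{e-1}$, subtract the edge vectors of these pieces that have boundary $\alpha_e$. The remainders $\delta_e\in\Lambda_e$ satisfy $z(\delta_e)=k\alpha_e$ and $\sum_e\delta_e=0$.

Write each $\delta_e$ as a sum of $k$ vectors of $\Lambda_e$ with boundary $\alpha_e$. This is possible because $\Lambda_e$ contains such a vector, which we may use $k-1$ times. Choose $g_0\in\Lambda$ with boundary $\alpha_0$. Obtain $g_i$ from $g_{i-1}$ by adding the next unused summand of $\delta_{i+1}$. Then $z(g_i)=\alpha_i$ and $g_{6k}=g_0$.

The last piece, the *spiral*, selects any set of the $g_i$, $i\in\mathbb Z/6k$, with no two indices consecutive. To build it, view each root as an arc between two terminals. Consecutive roots share alternately a tail and a head. So take a cycle of $6k$ alternately oriented unit arcs, the $i$-th representing $\alpha_i$. Feed each source of the cycle from its terminal by a unit arc, and drain each sink to its terminal by a unit arc. Put
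$$\eta(y)=(\text{number of cycle arcs used})-k.$$

Consider the flows with $\eta\le0$. The spiral contributes at most $k$ to $\ell_e(z(y))$. Equality holds exactly when it selects one vector from each pair $g_{i-1},g_i$ with $i\equiv e-1\pmod6$. So all flows maximizing $\ell_e$ have $\eta=0$, and their vectors $v(y)$ differ by elements of $\Lambda_e$.

Exactly one of these flows, $y_e$, also maximizes $\ell_{e+1}$. By construction, $v(y_e)-v(y_{e-1})=x_e-x_{e-1}$. Choose the offset so that $v(y_e)=x_e$ for all $e$.

A flow with $\eta\le0$ over the boundary of $D$ now has $\eta=0$ and an admissible $v(y)$. Over the interior, $v(y)$ is admissible and $H(z)=H$. This proves (b) and (c).

For (d), the Minkowski summands above are integral base polyhedra. So every integer point of their sum is a sum of integer points of the summands [Mu, Ch. 4]. Every integer point of the regular hexagon has the form $i\alpha_e+j\alpha_{e+1}$ with $i,j\ge0$ and $i+j\le k$. The spiral realizes it with $i+j$ cycle arcs. This proves Proposition 9. ∎

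## 6. Proof of Theorem 1

We solve the feasibility version of the node problem.

### Tension nodes

We extend an argument of [NNSZ] from linear to cubic labels. Choose default labels. By (Z), after fixing fewer than $K$ blocks, we need a set $X\in\mathcal R$ with $\rho(X)=r$. Represent $\mathcal R$ as the family of ideals of a poset, and let $X$ be a minimal solution.

Any set of maximal elements of $X$ may be removed. The resulting change in $\rho$ is a polynomial of degree at most three in the removal indicators, with no constant term.

Suppose $X$ has more than a suitable constant number of maximal elements. By Ramsey's theorem, there are $6K$ of them on which the coefficient of a monomial depends only on its degree. Since $K$ divides $\binom{6K}{i}$ for $i=1,2,3$, removing all $6K$ leaves $\rho$ unchanged. This contradicts minimality.

So $X$ has constantly many maximal elements, and we guess them.

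### Circulation nodes

We use induction on $|G|$. For $g\ne0$, call block $j$ *$g$-flexible at $x$* if $g\in S_j(z_j(x))-S_j(z_j(x))$. Let $N_g(x)$ be the number of such blocks. We run both of the following procedures.

**Many flexible blocks.** Suppose some solution has $N_g\ge2K$ for some $g$. For its $g$-flexible blocks, choose defaults $h_j$ with $h_j,h_j+g\in S_j(z_j)$. By (Z), we may assume that $K$ of them use their defaults.

Guess $g$, fix these $K$ blocks, and solve the remaining problem in $G/\langle g\rangle$. Any solution found has an error in $\langle g\rangle$. Correct it by changing $h_j$ to $h_j+g$ in a suitable number of the fixed blocks.

**Few flexible blocks.** Otherwise, every solution has fewer than $2K^2$ flexible blocks. Guess and fix those of one solution. The remaining instance has a solution $x^*$ with $N_g(x^*)=0$ for all $g\neq 0$.

Replace each remaining block by its network from Proposition 9. Blocks with the same sets $S(z)$ have the same *type*, and receive the same network and subgroup $H$. There are constantly many types. We seek a circulation such that:

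1. $\sum_j\lambda_j(y_j)=r$;
2. for each type, the sum of $\eta_j(y_j)$ over the blocks of that type is at most $0$;
3. $\displaystyle\prod_{g\ne0}\prod_{i=1}^{K^2}(N_g-i)\ne0$ over $\mathbb Q$.

Lift condition 1 to constantly many integer linear forms. Guess their values and the values of the sums in condition 2. Each $N_g$ has constant degree in the arc indicators, so Lemma 8 applies.

*Such a circulation exists.* Extend $x^*$ using (d). Each $S_j(z_j(x^*))$ is a singleton, so by (a)–(c) every $\lambda_j$ equals the true label. Conditions 1–3 follow.

*Every such circulation gives a solution.* Put $H'=\sum_jH_j(z_j)$, and consider one type. If some block of this type has $\eta_j<0$, then (c) gives $H\subseteq H'$, and we apply (a) to all blocks of the type. Otherwise condition 2 forces all their $\eta_j$ to vanish, and we apply (b). In both cases,
$$\lambda_j(y_j)\in S_j(z_j)+H'.$$
By condition 1, every choice of labels $h_j\in S_j(z_j)$ therefore satisfies $r-\sum_jh_j\in H'$.

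The group $H'$ is generated by the elements $g$ with $N_g>0$. By condition 3, each of them has $N_g>K^2$. So for each such $g$ we can reserve $K$ blocks that are $g$-flexible, with the reserved sets pairwise disjoint.

Give a block reserved for $g$ a label $h_j$ such that $h_j+g$ is also available. Label the other blocks arbitrarily. Write $r-\sum_jh_j=\sum_gn_gg$ with $0\le n_g<K$, and switch $n_g$ of the blocks reserved for $g$. The labels now sum to $r$. ∎

## 7. Proof of Theorem 2

Let $G$ be a $p$-group. We first solve the node problem for unary costs.

Let $\varphi_j(z)$ be the least cost in block $j$ with boundary $z$, and let $\rho_j(z)$ be a label attaining it. By (Z), after fixing fewer than $K$ blocks, we must minimize $\sum_j\varphi_j(z_j)$ subject to $\rho=\sum_j\rho_j(z_j)=r$.

At both kinds of node, $\rho$ has degree at most three in 0/1 variables. For each cyclic factor $\mathbb Z/q$ of $G$, write the corresponding component of $\rho-r$, minus 1, as a sum $s$ of monomials, with repetitions allowed. Then $\binom{s}{q-1}$ is an elementary symmetric polynomial in those monomials. By Lucas' theorem, it is nonzero modulo $p$ exactly when $s\equiv-1\pmod q$.

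The product over the cyclic factors is a polynomial $Q$ over $\mathbb F_p$, of degree at most $3K$, with
$$Q\ne0\iff\rho=r.$$

### Tension nodes

This part follows [NSuZ], with the polynomial viewpoint of [BGG].

The tension of $(\pi'-\pi)^+$ is $\sqsubseteq$ the tension of $\pi'-\pi$. Hence, by Lemma 4, $f=\sum_j\varphi_j$ is submodular on $\mathcal R$. Make $f$ injective by a small modular perturbation, and let $X^*$ minimize $f$ subject to $Q\ne0$. All sets at which $f$ is evaluated below belong to $\mathcal R$.

Let $\mathcal F$ consist of the sets $X\subsetneq X^*$ with $f(X)\le f(Y)$ whenever $X\subseteq Y\subseteq X^*$. For $X\in\mathcal F$ and any $Y\subseteq X^*$, submodularity gives $f(X\cap Y)\le f(Y)$. Applying this twice shows that $\mathcal F$ is closed under intersection. By the choice of $X^*$, the polynomial $Q$ vanishes on $\mathcal F$.

Suppose every subset of $X^*$ of size at most $3K$ lies in a member of $\mathcal F$. Inclusion–exclusion, applied to each monomial, gives
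$$Q(X^*)=\sum_{\emptyset\ne\mathcal I\subseteq\mathcal F}(-1)^{|\mathcal I|+1}Q\Big(\bigcap\mathcal I\Big)=0,$$
a contradiction. So some $A\subseteq X^*$ with $|A|\le3K$ lies in no member of $\mathcal F$. Then $X^*$ minimizes $f$ among the sets between $A$ and $X^*$, since any other minimizer would belong to $\mathcal F$.

By complementation, there is also a set $B$ disjoint from $X^*$, with $|B|\le3K$, such that $X^*$ minimizes $f$ among its supersets avoiding $B$. For every $X$ that contains $A$ and avoids $B$,
$$f(X)\ge f(X\cap X^*)+f(X\cup X^*)-f(X^*)\ge f(X^*).$$
We find $X^*$ by guessing $A$ and $B$ and minimizing a submodular function.

### Circulation nodes

**Lemma 12.** From the table of a block with $D\subseteq[-K,K]^3$, one can construct a constant-size network with linear costs whose cheapest flow with boundary $z\in D$ costs $\varphi(z)$ plus a constant independent of $z$. The arc costs are integers of size $O(1+\max|\varphi|)$.

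*Proof.* By Lemma 4, $\varphi$ is M-convex. That is, if $z_i>z'_i$, then for some $j$ with $z_j<z'_j$,
$$\varphi(z)+\varphi(z')\ge\varphi(z-e_i+e_j)+\varphi(z'+e_i-e_j).$$
Extend $\varphi$ to all integer triples with sum zero by $\min_{z'}\big(\varphi(z')+M\|z-z'\|_1\big)$, where $M=\max\varphi-\min\varphi$. Infimal convolution preserves M-convexity [Mu, Ch. 6].

Using arcs with fixed flow, translate so that $0\le z_1,z_2\le n:=2K$ on $D$. Write $\varphi(i,j)$ for the value at $z_1=i$, $z_2=j$, and put
$$\sigma(i,j)=\varphi(i,j)-\varphi(i-1,j),\qquad \tau(i,j)=\varphi(i,j)-\varphi(i,j-1).$$
M-convexity gives
$$w_{ij}:=\sigma(i,j)-\sigma(i,j-1)=\tau(i,j)-\tau(i-1,j)\ge0,$$
$$\sigma(i+1,j-1)\ge\sigma(i,j),\qquad \tau(i-1,j+1)\ge\tau(i,j).\tag{3}$$
So $\sigma$ and $\tau$ are nondecreasing in both arguments. Also,
$$d(i,j):=\sigma(i,j)-\tau(i,j)=\sigma(i,j-1)-\tau(i-1,j)$$
is nondecreasing in $i$ and nonincreasing in $j$.

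*The network.* Take vertices $u_{ij},v_{ij}$ for $1\le i,j\le n$. All arcs have unit capacity. There are two *crossing arcs* $u_{ij}\to v_{ij}$, with costs $0$ and $w_{ij}$.

Row $i$ has an entry arc from terminal 1 to $u_{i1}$, of cost $\sigma(i,0)$. It also has zero-cost arcs $v_{ij}\to u_{i,j+1}$ and a zero-cost arc from $v_{in}$ to terminal 3. Column $j$ is defined symmetrically, from terminal 2 to terminal 3, with entry cost $\tau(0,j)$.

Send one unit along each of the first $a$ rows and the first $b$ columns. Use the cheaper crossing arc wherever only one unit passes. The total cost is $\varphi(a,b)-\varphi(0,0)$.

*This flow is optimal.* Put $\mu=\sigma(a+1,b)$ and $\nu=\tau(a,b+1)$. Give the three terminals the potentials $\mu,\nu,0$, and put
$$\theta(u_{ij})=\min\{\mu-\sigma(i,j-1),\ \nu-\tau(i-1,j)\}^+,$$
$$\theta(v_{ij})=\min\{\mu-\sigma(i,j),\ \nu-\tau(i,j)\}^+.$$
It suffices to show that the potential drop is at least the cost on every used arc, and at most the cost on every unused arc.

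Consider a used row $i\le a$. The entry drop is at least $\sigma(i,0)$, because $\mu\ge\sigma(i,0)$. The other drops are nonnegative, by (3) and $\theta\ge0$.

On an unused row $i>a$ we have
$$\theta(u_{ij})=(\mu-\sigma(i,j-1))^+,\qquad \theta(v_{ij})=(\mu-\sigma(i,j))^+.$$
For $j\le b+1$ this follows from $d(i,j)\ge d(a+1,b+1)=\mu-\nu$. For larger $j$, both sides vanish. Hence the entry drop is at most $\sigma(i,0)$, and the drops on the other row arcs are zero. Columns are symmetric.

At a crossing, the drop lies in $[0,w_{ij}]$. It equals $w_{ij}$ when $i\le a$ and $j\le b$, because all terms in the minima are then nonnegative. It equals $0$ when $i>a$ and $j>b$. This verifies all the conditions. ∎

Substitute these networks for the blocks. Apply Lemma 8 over $\mathbb F_p$, with the filter $Q$, to each possible total cost. The least cost that occurs solves the node problem. This proves the theorem for unary costs.

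### General objectives

Work in $\hat L$ after the translation of Section 3, and let $N$ be the number of coordinates. Linear programming duality gives reduced costs $\bar c$ that agree with $c$ on $\hat L$ and satisfy $\bar c_ax_a\ge0$ within the bounds. The optimum value is now $\mathrm{OPT}-\mathrm{LP}$.

Guess the largest value $M$ of $|\bar c_a|$ on the support of an optimum. Then $M\le\mathrm{OPT}-\mathrm{LP}$. Fix to zero all coordinates with $|\bar c_a|>M$. If $M=0$, only feasibility remains.

Otherwise, round $\bar c$ towards zero to multiples of $\varepsilon M/(KN)$. After scaling, the costs are integers of size at most $KN/\varepsilon$. Rounding lowers the cost of every feasible point by an amount in $[0,\varepsilon M]$. So an optimum for the rounded costs has the claimed guarantee.

A run with $\varepsilon=1$ gives a bound $U$ between the gap and twice the gap. A second run with $\varepsilon=1/(U+1)$ is exact, since objective values are integers. Finally, by (1), the gap of (GTU) is at most $K\|c\|_1$. ∎

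## 8. Proof of Theorem 3

Put $W=A\mathbb R^n$ and $\Gamma=A\mathbb Z^n$. We seek $w\in\Gamma$ with $w\le b$. The index of $\Gamma$ in $W\cap\mathbb Z^m$ is the greatest common divisor of the maximal minors of $A$, so it is at most Δ.

Regular matroids are uniquely representable up to scaling [Ox, §6.6]. As in [Shi], we can therefore compute positive rationals $d_1,\dots,d_m$ and a regular space $W_0$ with $W=\operatorname{diag}(d)W_0$. The absolute value of the minor on a basis $B$ of the row matroid is proportional to $\prod_{a\in B}d_a$.

Give two rows the same colour if they lie in the same connected component of the matroid and have the same $d_a$. For a colour class $C$, the vectors of $W$ supported on $C$ form a regular space $W_C$, of dimension $\min_B|B\cap C|$. The direct sum $W'=\bigoplus_CW_C$ is regular.

**The codimension of $W'$ in $W$ is at most $\Delta^4$.** For any basis $B_0$, the codimension equals
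$$\sum_C\big(|B_0\cap C|-\min_B|B\cap C|\big).$$
Every basis reaches a basis of minimum absolute minor by at most $\Delta-1$ improving exchanges. By the greedy algorithm, all minimum bases meet each class in the same number of elements. Taking $B_0$ to be a minimum basis shows that each term is at most $\Delta-1$.

A term is nonzero only if its class lies in a component with several colours. Two rows $a,a'$ of one component can be exchanged in some basis, so $d_a/d_{a'}$ is a ratio of two integers in $[1,\Delta]$. Hence a component has at most $\Delta^2$ colours. Each component with several colours allows an independent strict increase of the minor, so there are at most $\Delta-1$ such components. The bound follows.

**Reduction to (GTU).** Find $\bar w\in W$ with $\bar w\le b$ by linear programming. If there is none, the instance is infeasible.

Suppose $w\in\Gamma$ is feasible. Write $w-\bar w$ as a conformal sum $\sum_i\lambda_ig_i$ of at most $m$ support-minimal vectors of $W$, with $\lambda_i\ge0$. By Cramer's rule we may take $g_i\in\Gamma$ with $\|g_i\|_\infty\le\Delta$. Subtracting $\sum_i\lfloor\lambda_i\rfloor g_i$ from $w$ gives a feasible point with $\|w-\bar w\|_\infty\le m\Delta$.

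Take a TU matrix with kernel $W'$. At most $\Delta^4$ of its rows suffice to define $W'$ inside $W$. Each of them has at most $2m^2\Delta+1$ possible values at $w$. Guess these values, and find $w^0\in\Gamma$ attaining them by solving a linear Diophantine system.

It remains to find $x\in W'\cap\Gamma$ with $x\le b-w^0$. Since $W'$ is regular, this is a (GTU) feasibility problem for the group $(W'\cap\mathbb Z^m)/(W'\cap\Gamma)$. This group has order at most Δ and can be computed by Smith normal form. Theorem 1 completes the proof. ∎
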